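\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Ga}{\mathbb{G}_{\mathrm a}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\an}{{\mathrm{an}}}
\newcommand{\et}{{\text{\rm\'et}}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\acl}{acl}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
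\newtheorem{art}[theo]{}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\title[Skeletons and the Characteristic]{Skeletons in Non-Archimedean Geometry and the Characteristic of the Ground Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over a non-archimedean field $K$. We show that the homotopy type of the Berkovich space $X^\an$ can determine both the characteristic and the residue characteristic of $K$. For every prime $p$, we construct a $p$-adic threefold whose homotopy type occurs for no smooth projective variety, of any dimension, over a field of equal characteristic or of another residue characteristic. We also construct a threefold whose homotopy type occurs only in characteristic $p$. In particular, there are dual complexes of $p$-adic semistable degenerations which do not arise from projective degenerations over $\C((t))$ or $\overline{\F}_p((t))$, even up to homotopy. These results follow from a rigidity theorem which encodes a finitely generated ring and a Tate elliptic curve in a homotopy type. The proof combines fibrations over curves with group configurations.
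\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mathscr X$ be a degeneration of complex projective manifolds over a disc whose central fiber has simple normal crossings. The dual complex of the central fiber is a basic invariant of $\mathscr X$. Every finite simplicial complex is the dual complex of a projective variety with simple normal crossings \cite{Kol}. It is a much harder problem to say which complexes occur when this variety is required to have a smoothing.

The same problem arises over any non-archimedean field $K$. For a smooth projective variety $X$ over $K$, the Berkovich space $X^\an$ has the homotopy type of a finite complex \cite{HL}. If the valuation is discrete, then the dual complex of an SNC-model of $X$ embeds in $X^\an$ as a retract, called the \emph{skeleton} of the model. For a strictly semistable model, it is a deformation retract \cite{Ber99}.

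Skeletons carry the data of the non-archimedean Monge--Amp\`ere equation. Boucksom, Favre and Jonsson \cite{BFJ} solved this equation for measures on a skeleton in residue characteristic zero. Gubler, Jell, K\"unnemann and Martin \cite{GJKM} treated equal characteristic $p$, and Fang, Gubler and K\"unnemann \cite{FGK} treated mixed characteristic, in both cases under hypotheses on resolution of singularities. The proofs in the three cases use different tools, but the polyhedral objects in the statements look alike. One may therefore hope for a Lefschetz principle which replaces a variety in mixed characteristic by a variety in equal characteristic with the same skeleton. Up to homotopy, this is possible for curves and for abelian varieties, whose Berkovich spaces are homotopy equivalent to graphs and to real tori.

The purpose of this paper is to show that there is no such principle, even if one keeps only the homotopy type and allows the dimension to change. Our results concern the topology of $X^\an$, and we make no claim about the Monge--Amp\`ere equation itself. We say that a topological space $\Delta'$ \emph{dominates} a space $\Delta$ if some continuous map $\Delta'\to\Delta$ induces an injection $H^*(\Delta,\Q)\to H^*(\Delta',\Q)$. This holds if the two spaces are homotopy equivalent, and also if $\Delta$ is a retract of $\Delta'$.

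\begin{theo}\label{thm-characteristic}
Let $p$ be a prime and let $k$ be an algebraic closure of $\Q_p$ or of $\F_p((t))$. There is a smooth projective threefold $X$ over $k$ with the following property: if $Z$ is a smooth projective variety of any dimension over a non-archimedean field $K$ and if $Z^\an$ dominates $X^\an$, then $K$ has the same characteristic and the same residue characteristic as $k$.

Moreover, every projective variety of dimension at least three over $k$ has a smooth projective alteration with this property.
\end{theo}

In terms of models, this has the following consequence.

\begin{cor}\label{cor-skeleton}
Let $K_0$ be the completed maximal unramified extension of $\Q_p$ or of $\F_p((t))$. Over a finite extension of $K_0$, there is a smooth projective threefold with a projective strictly semistable model whose skeleton $\Delta$ has the following property: if $\Delta$ is homotopy equivalent to the skeleton of an SNC-model of a smooth projective variety over a complete discretely valued field $K$, then $K$ has the same characteristic and the same residue characteristic as $K_0$.
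\end{cor}

To our knowledge, no such homotopy type was known before. Since Serre \cite{Ser}, it is known that a variety in characteristic $p$ need not lift to characteristic zero. Such examples do not restrict dual complexes, because very different special fibers can have the same dual complex. The closest earlier result is due to van Dobben de Bruyn \cite{vDdB}. He used the Siu--Beauville theorem and a subvariety of a product of curves to construct a variety which is not dominated by any liftable variety. We follow this general strategy. In our situation, however, the two varieties are related only by a continuous map, and there is no specialization from one to the other.

We will deduce Theorem \ref{thm-characteristic} from the following rigidity theorem.

\begin{theo}\label{thm-rigidity}
Let $k$ be an algebraically closed field with a non-trivial non-archimedean absolute value. Let $R\subset k$ be a finitely generated subring and let $j\in R$ with $|j|>1$. Then there is a projective threefold $Y$ over $k$ with the following property.

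Let $X$ be a smooth projective variety over $k$ with a surjective morphism to $Y$, and let $Z$ be a smooth projective variety over an algebraically closed non-archimedean field $K$. If $Z^\an$ dominates $X^\an$, then
\begin{itemize}
\item[(i)] there is a ring homomorphism $\theta\colon R\to K$ with $|\theta(j)|>1$, and
\item[(ii)] $Z$ has a surjective morphism to the elliptic curve over $K$ with invariant $\theta(j)$.
\end{itemize}
\end{theo}

For $R=\Z[1/p]$ and $j=1/p$, assertion (i) says that $0<|p|<1$ in $K$.

In Section \ref{sec-topology}, we recall how topological and \'etale cohomology classes are related. In Section \ref{sec-fibrations}, we show that a continuous map from $Z^\an$ to a graph which has rank at least two on $H^1$ gives a fibration of $Z$ over a curve. In characteristic zero, this follows from the work of Siu, Beauville and Catanese \cite{Siu,Cat}. In positive characteristic, we give a proof based on the growth of $p$-ranks in \'etale coverings.

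In Section \ref{sec-cup}, we prove that topological cup products decide whether such fibrations are algebraically independent. This is a homotopical counterpart of Yu's observation \cite{Yu} that tropicalization preserves algebraic matroids. We also show that a linear relation between classes from three fibrations produces a Tate elliptic curve.

Evans and Hrushovski \cite{EH91,EH95} showed how to recover groups and fields from algebraic dependence. Their methods have been used to prescribe the characteristics in which a matroid is algebraic \cite{CV}, and to prove that algebraicity of matroids is undecidable \cite{BY}. Matroids alone are not enough for our purpose, as they do not see the absolute value. In Sections \ref{sec-groups} and \ref{sec-ring}, we adapt these methods to show that every realization of a suitable finite configuration either respects the ring operations or is linear. In Section \ref{sec-proofs}, we prove the results stated above. The Tate curve is used twice there: it rules out the linear realizations, and it gives the inequality $|\theta(j)|>1$.

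\addtocontents{toc}{\protect\setcounter{tocdepth}{0}}
\section*{Notations and conventions}
\addtocontents{toc}{\protect\setcounter{tocdepth}{1}}

Varieties are integral, separated and of finite type over a field. A \emph{non-archimedean field} $K$ is complete for a non-trivial non-archimedean absolute value. In particular, it is uncountable. We write $\C_K$ for the completion of an algebraic closure of $K$. If $X$ is a variety over a valued field which is not complete, then $X^\an$ denotes the Berkovich space of its base change to the completion.

An \emph{SNC-model} is a regular proper model whose special fiber has simple normal crossing support. Its skeleton is a retract of the Berkovich space of the generic fiber in every characteristic \cite[\S 3.1]{MN}.

A \emph{Tate curve} is an elliptic curve over an algebraically closed non-archimedean field which does not have good reduction. Equivalently, its invariant satisfies $|j|>1$. This property is preserved by isogenies. A Tate curve has endomorphism ring $\Z$, and its Berkovich space is homotopy equivalent to a circle.

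\section{Topological and \'etale cohomology}\label{sec-topology}

Let $Y$ be a projective variety over a non-archimedean field $K$.

\begin{art}\label{tame}
The space $Y^\an$ is compact and connected. It is locally contractible and homotopy equivalent to a finite simplicial complex \cite[Ch.~14]{HL}. Hence its singular cohomology agrees with its \v Cech cohomology. Its topological dimension is at most $\dim Y$ \cite[\S 3.4]{Ber90}, and so $H^q(Y^\an,\Q)=0$ for $q>\dim Y$.
\end{art}

\begin{art}\label{transfer}
If a finite group acts on a compact Hausdorff space, then the quotient map is injective on \v Cech cohomology with rational coefficients. We use this in two situations.

First, let $Y$ be normal and let $Y'$ be its normalization in a finite normal extension of $K(Y)$. Then $Y^\an$ is the quotient of $(Y')^\an$ by the automorphism group of the extension. Therefore $H^*(Y^\an,\Q)\to H^*((Y')^\an,\Q)$ is injective.

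Second, let $Y$ be geometrically integral. For a finite normal extension $K'/K$, the space $Y^\an$ is the quotient of $Y_{K'}^\an$ by the automorphism group of $K'/K$ \cite[Prop.~1.3.5]{Ber90}. Passing to the limit over $K'$, we see that $Y_{\C_K}^\an$ dominates $Y^\an$.
\end{art}

\begin{art}\label{comparison}
Now let $K$ be algebraically closed. We fix a prime $\ell$ different from the residue characteristic and an isomorphism $\Z_\ell(1)\simeq\Z_\ell$. By GAGA, a finite topological covering of $Y^\an$ is the analytification of a finite \'etale covering of $Y$. Thus $\pi_1^\et(Y)$ surjects onto the profinite completion of $\pi_1(Y^\an)$.

The projection from the \'etale site of $Y^\an$ to the underlying topological space, together with Berkovich's comparison theorem \cite[\S 7]{Ber93}, gives a functorial ring homomorphism
\[
\gamma\colon H^*(Y^\an,\Q)\longrightarrow H^*_\et(Y,\Q_\ell).
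\]
In degree one, $\gamma$ and its $\Q_\ell$-linear extension are injective. Indeed, a topological $\Z/\ell^m$-covering which is trivial as an \'etale covering is trivial.

For smooth $Y$, Kummer theory identifies $H^1_\et(Y,\Q_\ell)$ with the rational Tate module $V_\ell\Pic(Y)$. Recall also that a surjective morphism of smooth projective varieties is injective on $\Q_\ell$-cohomology. Hence it is injective on $H^1$ of the Berkovich spaces with rational coefficients.
\end{art}

\section{Maps to graphs and fibrations over curves}\label{sec-fibrations}

In this section and the next one, $Z$ is a smooth projective variety over an algebraically closed non-archimedean field $K$ of any characteristic.

\begin{prop}\label{fibration}
Let $g\colon Z^\an\to\Gamma$ be a continuous map to a finite connected graph such that $V\coloneqq g^*H^1(\Gamma,\Q)$ has dimension at least two. Then there is a surjective morphism $h\colon Z\to C$ to a smooth projective curve with $\gamma(V)\subset h^*H^1_\et(C,\Q_\ell)$.
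\end{prop}

The idea of finding fibrations through cohomology jump loci in $\Pic^0(Z)$ goes back to Green and Lazarsfeld \cite{GL} and to Beauville. In positive characteristic, one has to use the Frobenius stable part of cohomology, as in the generic vanishing theory of Hacon and Patakfalvi \cite{HP}. We give a direct argument for the case that we need.

\begin{proof}
The image $F$ of $\pi_1(Z^\an)$ in $\pi_1(\Gamma)$ is a free group of finite rank $r$. We have $V\subset\Hom(F,\Q)$ and hence $r\geq2$. By \ref{comparison} and Kummer theory, the group
\[
\Theta\coloneqq\Hom(F,\mu_{\ell^\infty}(K))\simeq(\Q_\ell/\Z_\ell)^r
\]
embeds into $\Pic(Z)$, and $\gamma(V)\subset V_\ell\Theta$. Since $\Theta$ is divisible, it lies in $\Pic^0(Z)$, and its Zariski closure is an abelian variety $B$ of dimension $d\geq1$. We write $L_b$ for the line bundle on $Z$ given by $b\in B(K)$.

Let $A$ be the dual of $B$. The Poincar\'e bundle gives a non-constant morphism $a\colon Z\to A$ such that $a^*\colon B=\Pic^0(A)\to\Pic^0(Z)$ is the inclusion. In particular, $\gamma(V)\subset a^*H^1_\et(A,\Q_\ell)$. It is enough to show that $a(Z)$ is a curve, as we may then take for $C$ its normalization.

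Suppose first that $K$ has characteristic zero. By the Lefschetz principle, we may check the claim over $\C$. The cup product vanishes on $V_\ell\Theta$ because $H^2(F,\Q)=0$. Catanese's isotropic subspace theorem \cite[Thm.~1.10]{Cat} states that a subspace of $H^1(Z(\C),\C)$ of dimension at least two on which the cup product vanishes is pulled back along a fibration over a curve. We apply it to $V_\ell\Theta\otimes_{\Q_\ell}\C$. Then $\Theta$, and hence $B$, lies in the image of the Jacobian of this curve. Therefore $a$ contracts the fibers, and $a(Z)$ is a curve.

From now on, let $K$ have characteristic $p>0$. For $b\in B(K)$ and $e\geq1$, the absolute Frobenius gives a $p^e$-linear map
\[
\Phi^e_b\colon H^1(Z,L_b)\longrightarrow H^1(Z,L_{p^eb}).
\]
For a proper $K$-scheme $W$, Artin--Schreier theory identifies $H^1_\et(W,\F_p)\otimes K$ with the largest subspace of $H^1(W,\Ocal_W)$ on which Frobenius is bijective. This subspace is the image of every large power of Frobenius.

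\emph{Step 1: For $b\in\Theta$, we have $\Phi^e_b\neq0$ for all $e$.}

View $b$ as a character of $F$, let $F'$ be its kernel, and let $W\to Z$ be the corresponding cyclic \'etale covering with group $G=F/F'$. The isotypic components of $H^1(W,\Ocal_W)$ under $G$ are the spaces $H^1(Z,L_{ib})$. The Frobenius of $W$ restricts to the maps $\Phi^1_{ib}$ on them.

The $G$-module $H^1_\et(W,\F_p)\otimes K$ contains $H^1(F',K)$. The order of $G$ is prime to $p$, so the isotypic components of $H^1(F',K)$ are the groups $H^1(F,\psi)$ for the characters $\psi\colon G\to K^\times$. By the Euler characteristic formula for a free group, each of them has dimension at least $r-1\geq1$. Thus $H^1(Z,L_b)$ contains a non-zero element of the subspace on which Frobenius is bijective. This proves Step 1.

\emph{Step 2: There are a power $q=p^e$ and a dense open subset $U\subset B$ such that $\Phi_b^{me}\neq0$ for all $m\geq1$ whenever $q^ib\in U$ for all $i\geq0$.}

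Let $\mathscr P$ be the Poincar\'e bundle on $Z\times B$. The $e$-th power of the absolute Frobenius of $Z\times B$ gives a $p^e$-linear map between the first direct images of $\mathscr P$ and of $\mathscr P^{\otimes p^e}$ on $B$. On a dense open subset, both sheaves are locally free and commute with base change. Hence $\Phi^e_b$ has constant rank $r_e$ on a dense open subset $U_e$. The sequence $(r_e)$ is non-increasing. As $\Theta$ is dense, Step 1 gives $r_e\geq1$.

Choose $e$ with $r_e=r_{2e}$ and put $U\coloneqq U_e\cap U_{2e}$. For $b\in U$, the identity $\Phi^{2e}_b=\Phi^e_{qb}\circ\Phi^e_b$ shows that $\Phi^e_{qb}$ is injective on the image of $\Phi^e_b$. Applying this to $b,qb,q^2b,\dots$ proves Step 2.

\emph{Step 3: Let $n=q^f-1$ and let $Z_n\to Z$ be the pullback of $[n]\colon A\to A$ along $a$. For large $f$, we have}
\begin{equation}\label{lower-bound}
\dim H^1_\et(Z_n,\F_p)\geq\tfrac12\,n^{2d}.
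\end{equation}

A fixed subvariety $W\subset B$ of dimension $w$ contains $O(n^{2w})$ points of $B[n]$. To see this, choose $w$ hyperplane sections through $0$ which together meet $[n]W$ in a finite set. Their pullbacks under $[n]$ are numerically equivalent to $n^2$ times a hyperplane section, so they meet $W$ in at most $n^{2w}\deg W$ points.

It follows that only $O(n^{2d-2})$ of the $n^{2d}$ points of $B[n]$ lie outside $U$. Multiplication by $q$ permutes $B[n]$ with orbits of size at most $f$. For large $f$, at least half of the points of $B[n]$ therefore satisfy the hypothesis of Step 2.

The direct image of $\Ocal_{Z_n}$ on $Z$ is $\bigoplus_{b\in B[n]}L_b$. In particular, $Z_n$ is connected. If $f$ divides $m$, then the $me$-th power of Frobenius on $H^1(Z_n,\Ocal_{Z_n})$ preserves each summand $H^1(Z,L_b)$ and acts on it by $\Phi^{me}_b$. Taking $m$ large, we get \eqref{lower-bound}.

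\emph{Step 4: The variety $a(Z)$ is a curve.}

Suppose that $\dim a(Z)\geq2$. By cutting with general hyperplanes, we find a smooth surface $\Sigma\subset Z$ with $\dim a(\Sigma)=2$ and with $\pi_1^\et(\Sigma)\to\pi_1^\et(Z)$ surjective. Its preimage $\Sigma_n$ in $Z_n$ is connected, and $H^1_\et(Z_n,\F_p)$ injects into $H^1_\et(\Sigma_n,\F_p)$.

Fix a very ample divisor $H$ on $A$. Let $D_n$ be the pullback of a general member of $|H|$ under the second projection $\Sigma_n=\Sigma\times_{A,[n]}A\to A$. This divisor is effective, nef and big. An effective nef and big divisor $D$ on a smooth projective surface is numerically connected and satisfies $h^0(\Ocal_D)=1$, in any characteristic \cite[Lemmas 2 and 3]{Ram}. This applies to $D_n$ and to its pullback to each connected finite \'etale covering of $\Sigma_n$. Hence $H^1_\et(\Sigma_n,\F_p)$ injects into $H^1_\et(D_n,\F_p)$, and
\[
\dim H^1_\et(Z_n,\F_p)\leq h^1(\Ocal_{D_n})=1+\tfrac12\,(D_n^2+K_{\Sigma_n}\cdot D_n).
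\]
The covering $\Sigma_n\to\Sigma$ is \'etale of degree $n^{2d}$, and $n^2D_n$ is numerically equivalent to the pullback of $H_\Sigma\coloneqq(a^*H)|_\Sigma$. We get
\[
D_n^2=n^{2d-4}\,H_\Sigma^2,\qquad K_{\Sigma_n}\cdot D_n=n^{2d-2}\,K_\Sigma\cdot H_\Sigma.
\]
This contradicts \eqref{lower-bound} for large $f$.
\end{proof}

\section{Cup products and Tate curves}\label{sec-cup}

\begin{defi}
Let $h\colon Z\to C$ be a surjective morphism to a smooth projective curve. We say that a class $\eta\in H^1(Z^\an,\Q)$ \emph{belongs to} $h$ if $\eta\neq0$ and $\gamma(\eta)\in h^*H^1_\et(C,\Q_\ell)$.
\end{defi}

\begin{prop}\label{independence}
For $i=1,\dots,m$, let $\eta_i$ belong to $h_i\colon Z\to C_i$. Then the morphism $h=(h_1,\dots,h_m)\colon Z\to C_1\times\dots\times C_m$ is surjective if and only if $\eta_1\cup\dots\cup\eta_m\neq0$ in $H^m(Z^\an,\Q)$.
\end{prop}

\begin{proof}
Write $\gamma(\eta_i)=h_i^*y_i$. The classes $y_i$ are non-zero, and hence so is their exterior product. If $h$ is surjective, then the pullback $\gamma(\eta_1\cup\dots\cup\eta_m)$ of this product is non-zero.

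Now suppose that $h$ is not surjective. Choose smooth projective curves $D_i$ with morphisms $s_i\colon D_i\to Z$ such that $h_is_i$ is finite. Let $\nu\colon Z'\to Z$ be the normalization in a finite normal extension of $K(Z)$ into which each $K(D_i)$ embeds over $K(C_i)$. As $Z'$ is normal, we get morphisms $h_i'\colon Z'\to D_i$ with $h_is_ih_i'=h_i\nu$.

The classes $\nu^*\eta_i$ and $(h_i')^*s_i^*\eta_i$ both have the image $(h_i\nu)^*y_i$ under $\gamma$, so they are equal by \ref{comparison}. Thus $\nu^*(\eta_1\cup\dots\cup\eta_m)$ is the pullback of a class in $H^m(W^\an,\Q)$, where $W$ is the image of $Z'$ in $D_1\times\dots\times D_m$. We have $\dim W=\dim h(Z)<m$, so this group vanishes by \ref{tame}. The claim follows because $\nu^*$ is injective by \ref{transfer}.
\end{proof}

The next lemma is well known in model theory, see \cite[\S 2.2]{EH91} and \cite{Zie}.

\begin{lemma}\label{cosets}
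Let $K\subset\Omega$ be algebraically closed fields and let $A$ be a commutative algebraic group over $K$. Let $P_1,P_2\in A(\Omega)$. Suppose that each of $P_1$, $P_2$ and $P_1+P_2$ has transcendence degree one over $K$, and that $(P_1,P_2)$ has transcendence degree two. Then the Zariski closures over $K$ of these three points are cosets of the same connected one-dimensional subgroup of $A$.
\end{lemma}

\begin{proof}
The closures are irreducible curves $W_1,W_2,W_3$, and $(P_1,P_2)$ is generic in $W_1\times W_2$. Hence $w+W_2=W_3$ for every $w\in W_1$. So a translate of $W_1$ lies in the stabilizer of $W_2$. This stabilizer has dimension one, and the three curves are cosets of its identity component.
\end{proof}

\begin{prop}\label{tate}
For $i=1,2,3$, let $\eta_i$ belong to $h_i\colon Z\to C_i$. Suppose that $\eta_1+\eta_2=\eta_3$ and that $(h_1,h_2)\colon Z\to C_1\times C_2$ is surjective. Then there are a Tate curve $E'$ over $K$ and finite morphisms $\alpha_i\colon C_i\to E'$ with
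\begin{equation}\label{sum}
\alpha_1h_1+\alpha_2h_2=\alpha_3h_3.
\end{equation}
\end{prop}

\begin{proof}
Write $\gamma(\eta_i)=h_i^*y_i$ and let $J_i$ be the Jacobian of $C_i$. Let $B$ be the reduced identity component of the kernel of
\[
h_1^*+h_2^*-h_3^*\colon J_1\times J_2\times J_3\longrightarrow\Pic^0(Z).
\]
Then $y\coloneqq(y_1,y_2,y_3)$ lies in $V_\ell B$. Let $E'$ be the dual of $B$. The duals of the projections $B\to J_i$, composed with Abel--Jacobi maps, give morphisms $\alpha_i\colon C_i\to E'$. Viewing $y$ as a class in $H^1_\et(E',\Q_\ell)$, we have $\alpha_i^*y=y_i\neq0$. So no $\alpha_i$ is constant.

The morphism $\alpha_1h_1+\alpha_2h_2-\alpha_3h_3$ induces the zero map on $\Pic^0$, and hence it is constant. After translating $\alpha_3$, we get \eqref{sum}. We apply Lemma \ref{cosets} to the values of $\alpha_1h_1$ and $\alpha_2h_2$ at the generic point of $Z$. It shows that the curves $\alpha_i(C_i)$ are cosets of one elliptic curve in $E'$. As $J_1\times J_2\times J_3\to E'$ is surjective, $E'$ is equal to this elliptic curve.

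Suppose that $E'$ has good reduction. Choose a smooth projective curve $D$ with a morphism to $Z$ such that the composition $\beta\colon D\to E'$ with $\alpha_1h_1$ is finite. After multiplying by a positive integer, we may assume that $y\in H^1_\et(E',\Z_\ell)$ and that $\beta^*y$ comes from $H^1(D^\an,\Z)$.

Let $\zeta\in(E')^\an$ be the point which reduces to the generic point of the good reduction, and let $z\in D^\an$ lie over $\zeta$. A connected \'etale covering of $E'$ of $\ell$-power degree reduces to a connected \'etale covering of the same degree. Hence $y$ restricts to a non-zero homomorphism from the absolute Galois group of the completed residue field $\mathscr H(\zeta)$ to $\Z_\ell$. As $\Z_\ell$ is torsion free, it remains non-zero over the finite extension $\mathscr H(z)$. But every topological covering of $D^\an$ splits over $\mathscr H(z)$. This contradiction shows that $E'$ is a Tate curve.
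\end{proof}

\section{Group configurations}\label{sec-groups}

In this section and the next one, $K\subset\Omega$ are algebraically closed fields and $K$ is uncountable. No absolute value is involved.

\begin{art}
For $\Omega$-valued points $x_1,\dots,x_n$ of varieties over $K$, we write $\acl(x_1,\dots,x_n)$ for the algebraic closure of $K(x_1,\dots,x_n)$ in $\Omega$. We write $x\sim y$ if $\acl(x)=\acl(y)$.

By a \emph{one-dimensional group}, we mean $\Ga$, $\Gm$ or an elliptic curve over $K$. For such a group $G$, we put
\[
V_G\coloneqq G(\Omega)/G(K)
\]
and we write $V_G$ additively. An isogeny $G\to H$ induces a bijection $V_G\to V_H$. A composition of such bijections and their inverses is called a \emph{quasi-isogeny}. For $u\in V_G$, the field $\acl(u)$ is well defined and is unchanged by quasi-isogenies. It is equal to $K$ if and only if $u=0$.

The group $V_G$ is a vector space over the skew field of fractions $D_G$ of $\End(G)$. The quasi-isogenies of $V_G$ to itself are the elements of $D_G^\times$. If $G\neq\Ga$, then $D_G$ is countable. In characteristic zero, we have $D_{\Ga}=K$. In characteristic $p$, the ring $\End(\Ga)$ consists of the additive polynomials. Its group of units is $K^\times$, and it is a left and right principal ideal domain because $K$ is perfect. In particular, every finitely generated $\End(\Ga)$-submodule of a line in $V_{\Ga}$ is cyclic.
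\end{art}

\begin{lemma}\label{quasi-isogeny}
Let $u_1,u_2\in V_G$ be such that $\acl(u_1,u_2)$ has transcendence degree two over $K$. Let $v_1,v_2\in V_H$ satisfy $v_1\sim u_1$, $v_2\sim u_2$ and $v_1+v_2\sim u_1+u_2$. Then there is a quasi-isogeny which maps $u_1$ to $v_1$ and $u_2$ to $v_2$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{cosets} to representatives of $(u_1,v_1)$ and $(u_2,v_2)$ in $G\times H$. The resulting subgroup maps to both factors by isogenies.
\end{proof}

We will use the following case of Hrushovski's group configuration theorem, see \cite[\S 2.1]{EH91}.

\begin{theo}[Evans--Hrushovski]\label{EH}
Let $t_1,t_2,t_3,t_{12},t_{23},t_{123}\in\Omega$ be pairwise algebraically independent over $K$. Suppose that the dependent triples among them are exactly
\[
\{t_1,t_2,t_{12}\},\quad\{t_2,t_3,t_{23}\},\quad\{t_{12},t_3,t_{123}\},\quad\{t_1,t_{23},t_{123}\}.
\]
Then there are a one-dimensional group $G$ and $u_1,u_2,u_3\in V_G$ with $t_I\sim\sum_{i\in I}u_i$ for each of the six indices $I$.
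\end{theo}

The next lemma compares two group structures which are related in the same way as addition and multiplication. It is modelled on the reconstruction of a field in \cite{EH95}.

\begin{lemma}\label{two-groups}
Let $u_1,u_2\in V_G$ be such that $\acl(u_1,u_2)$ has transcendence degree two over $K$, and put $u_3\coloneqq u_1+u_2$. Let $v_1,v_2,v_3\in V_H$ satisfy $v_i\sim u_i$ and $v_1-v_3\sim v_2-v_3$. Then one of the following holds:
\begin{itemize}
\item[(a)] For each $i$, there is a quasi-isogeny which maps $u_i$ to $v_i$.
\item[(b)] We have $G=\Ga$ and $H=\Gm$. There are $\varphi\in D_G^\times$, $\rho\in\Q^\times$ and $\tau_1,\tau_2,\tau_3\in\Omega^\times$ with $\tau_1+\tau_2=\tau_3$, such that $\tau_i$ represents $\varphi u_i$ in $V_{\Ga}$ and $\rho v_i$ in $V_{\Gm}$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: A group of symmetries.}
Choose representatives $\hat u_i\in G(\Omega)$ and $\hat v_i\in H(\Omega)$. Put
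\[
\Omega'\coloneqq\acl(u_1,u_2),\qquad\Omega_1\coloneqq\acl(v_1),\qquad M\coloneqq\acl(v_1-v_3).
\]
The fields $\Omega_1$ and $M$ have transcendence degree one over $K$, and $\Omega'$ is algebraic over their compositum. Hence they are linearly disjoint over $K$, and every $K$-automorphism of $\Omega_1$ extends to an automorphism of $\Omega'$ over $M$.

Let $\mathscr G$ be the group of automorphisms $\sigma$ of $\Omega'$ over $M$ for which $\delta(\sigma)\coloneqq\sigma\hat v_1-\hat v_1$ lies in $H(K)$. Then $\delta\colon\mathscr G\to H(K)$ is a surjective homomorphism. All differences $\hat v_i-\hat v_1$ are defined over $M$, so $\sigma\hat v_i=\hat v_i+\delta(\sigma)$ for each $i$. It follows that $\sigma u_i\sim u_i$. By Lemma \ref{quasi-isogeny}, there is $\chi(\sigma)\in D_G^\times$ with
\[
\sigma u_i=\chi(\sigma)u_i\qquad(i=1,2,3).
\]
The subgroup $\mathscr N$ defined by $\chi(\sigma)=1$ is the kernel of the action of $\mathscr G$ on the line $D_Gu_1$. Hence it is normal.

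Suppose that $\delta(\mathscr N)$ is infinite. Then the closure of $(\hat u_i,\hat v_i)$ in $G\times H$ is a curve which is stable under infinitely many translations. It is therefore a coset of a subgroup, and (a) holds.

From now on, let $\delta(\mathscr N)$ be finite. Then $\mathscr G/\mathscr N$ is uncountable, so $\chi$ takes uncountably many values. This forces $G=\Ga$.

\emph{Step 2: There is $\varphi\in D_G^\times$ with $\varphi\chi(\sigma)\varphi^{-1}\in K^\times$ for all $\sigma\in\mathscr G$.}
This is clear in characteristic zero, so assume that the characteristic is $p>0$. Let $\mathscr N_0\coloneqq\mathscr N\cap\ker\delta$, and let $L$ be its fixed field in the separable closure of $K(\hat v_1)$. As $\mathscr N_0$ is normal, $L$ is stable under $\mathscr G$. Every automorphism of $\Omega_1$ over $K(\hat u_1,\hat v_1)$ extends to an element of $\mathscr N_0$, so $L$ is finite over $K(\hat v_1)$.

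The elements $\sigma\hat u_1-\hat u_1$ with $\sigma\in\mathscr N_0$ form a subgroup of $K$. It is finite because $\hat u_1$ is algebraic over $K(\hat v_1)$. Apply to $\hat u_1$ an additive polynomial with this kernel, and then a large power of Frobenius. The result lies in $L$. Hence
\[
\Lambda\coloneqq D_Gu_1\cap(L/K)
\]
is a non-zero $\End(\Ga)$-submodule of $V_{\Ga}=\Omega/K$, and it is stable under $\mathscr G$.

Choose $w\in L$ representing a non-zero element of $\Lambda$ with $[L:K(w)]$ minimal. The submodule generated by $w$ and any other element of $\Lambda$ is cyclic, say generated by $w_0\in L$. Then $w$ is an additive polynomial in $w_0$ plus a constant. By minimality, this polynomial has degree one. Thus $w$ generates $\Lambda$. Each $\sigma\in\mathscr G$ maps this generator to a generator, and hence multiplies it by an element of $K^\times$. Writing the class of $w$ as $\varphi u_1$ proves Step 2.

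\emph{Step 3: Conclusion.}
Choose $\sigma\in\mathscr G$ such that $\mu\coloneqq\varphi\chi(\sigma)\varphi^{-1}\in K^\times$ is not a root of unity. The class $\varphi u_i$ has a unique representative $\tau_i\in\Omega'$ with $\sigma\tau_i=\mu\tau_i$. Uniqueness gives $\tau_1+\tau_2=\tau_3$.

The closure of $(\tau_i,\hat v_i)$ in $\Gm\times H$ is a curve which is stable under translation by the point $(\mu,\delta(\sigma))$ of infinite order. So it is a coset. It follows that $H=\Gm$ and that $\tau_i^{m_i}\hat v_i^{-n_i}\in K^\times$ for some non-zero integers $m_i,n_i$. Applying $\sigma$, we get $\mu^{m_i}=\delta(\sigma)^{n_i}$. As $\mu$ is not a root of unity, $\rho\coloneqq n_i/m_i$ does not depend on $i$. This proves (b).
\end{proof}

\begin{rem}\label{uniqueness}
We call a map $\Omega\to\Omega$ a \emph{twist} if it has the form $\tau\mapsto\kappa\tau^r$ with $\kappa\in K^\times$, where $r=1$ in characteristic zero and $r\in p^{\Z}$ in characteristic $p$. If $\tau_1,\tau_2,\tau_3$ are as in (b), then so are their images under a twist, with new values of $\varphi$ and $\rho$.

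Conversely, suppose that $\tau,\tilde\tau\in\Omega\setminus K$ span the same line in $V_{\Ga}$ and the same line in $V_{\Gm}$. Then $\tilde\tau$ is a twist of $\tau$. Indeed, we can write $\tau=w^m$ and $\tilde\tau=\kappa w^n$ with $m>0$ and $n\neq0$. We also have $\alpha(\tau)-\beta(\tilde\tau)\in K$ for non-zero additive polynomials $\alpha$ and $\beta$. Comparing the highest powers of $w$ gives $m\deg\alpha=n\deg\beta$.
\end{rem}

\section{Recovering a ring from algebraic dependence}\label{sec-ring}

Let $k\subset\Omega_0$ be a second pair of algebraically closed fields. We assume no relation between $k$ and $K$.

\begin{defi}
Let $S$ be a finite set of transcendental elements in an extension field of $k$. A \emph{realization} of $S$ in $\Omega/K$ is a map $S\to\Omega$, $s\mapsto s'$, such that a family of at most three elements of $S$ is algebraically independent over $k$ if and only if the family of their images is algebraically independent over $K$.
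\end{defi}

One cannot expect every realization to respect the field operations. In characteristic zero, passing to differentials gives a realization by linear forms, as observed by Ingleton \cite{Ing}. This is the reason for the second alternative below.

\begin{prop}\label{dichotomy}
Let $T\subset\Omega_0$ be a finite set containing $0$ and $1$. Then there is a finite set $S\supset T\setminus k$ of transcendental elements over $k$, in an extension field of $\Omega_0$, with the following property. For every $\Omega/K$ and every realization of $S$ in $\Omega/K$, one of the following holds:
\begin{itemize}
\item[(F)] There is a map $\theta\colon T\to\Omega$ with $\theta(s)\in K$ for $s\in k$ and $\theta(s)\sim s'$ for $s\notin k$. It satisfies $\theta(1)=1$, it vanishes only at $0$, and it preserves all relations $r=s+t$ and $r=st$ in $T$.
\item[(L)] There are a one-dimensional group $H$ and a map $\lambda\colon T\to V_H$ with $\lambda(s)=0$ for $s\in k$ and $\lambda(s)\sim s'$ for $s\notin k$. It satisfies $\lambda(r)\in D_H\lambda(s)+D_H\lambda(t)$ whenever $r=s+t$, $r=st$ or $r=s/t$ in $T$.
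\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: The set $S$.}
Let $a,b,c,z_1,z_2$ be algebraically independent over $\Omega_0$. If $x$ and $y$ are algebraically independent over $k$, then we call $(x,y,x+y)$ an \emph{additive triple} and $(x,y,xy)$ a \emph{multiplicative triple}. Put $T^*\coloneqq T\setminus\{0\}$ and
\[
T_1\coloneqq\{\,sa,\ sb,\ sa+b,\ stab\mid s,t\in T^*\}.
\]
Let $\mathscr T$ be the set of the following additive triples:
\begin{itemize}
\item all additive triples with entries in $T_1$;
\item $(x,c,x+c)$ for $x\in T_1$;
\item $(xy,xc,xy+xc)$ for each multiplicative triple $(x,y,xy)$ with entries in $T_1$.
\end{itemize}
Each triple in $\mathscr T$ shares an entry with a triple in $\mathscr T$ which contains $c$. Let $T_2$ consist of $T\setminus k$ and of the five elements
\[
x,\quad y,\quad x+y,\quad\frac x{x+y},\quad\frac y{x+y}
\]
for each $(x,y,x+y)\in\mathscr T$. Finally, put
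\[
S\coloneqq\{z_1,\ z_2,\ z_1+z_2,\ z_1z_2\}\cup\{x,\ z_2+x,\ z_1+z_2+x,\ z_2x,\ z_1z_2x\mid x\in T_2\}.
\]
We now fix a realization of $S$.

\emph{Step 2: Additive and multiplicative coordinates.}
For $x\in T_2$, Theorem \ref{EH} applies to the images of
\[
z_1,\quad z_2,\quad x,\quad z_1+z_2,\quad z_2+x,\quad z_1+z_2+x.
\]
The elements $z_1$, $z_2$ and $z_1+z_2$ do not depend on $x$. By Lemma \ref{quasi-isogeny}, we may therefore take the same group $G$ and the same elements $u_1,u_2$ for all $x$. We get a map $u\colon T_2\to V_G$ with
\[
u(x)\sim x',\qquad u_2+u(x)\sim(z_2+x)'.
\]
We claim that $u(r)=u(x)+u(y)$ for each additive triple $(x,y,r)$ in $T_2$. The element $u(r)-u(y)$ is defined over both of the fields
\[
\acl(r',y')\qquad\text{and}\qquad\acl((z_2+r)',(z_2+y)').
\]
These fields have transcendence degree two and contain $x'$. They are distinct because $r$, $y$ and $z_2+y$ are algebraically independent. So their intersection is $\acl(x')$. Hence $u(r)-u(x)-u(y)$ is defined over $\acl(x')$. By symmetry it is also defined over $\acl(y')$, and so it is zero.

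The same argument with products in place of sums gives a one-dimensional group $H$ and a map $v\colon T_2\to V_H$ with $v(x)\sim x'$, such that $v(xy)=v(x)+v(y)$ for each multiplicative triple in $T_2$.

For $s\in T^*$, we put $\lambda(s)\coloneqq v(sa)-v(a)$, and we put $\lambda(0)\coloneqq0$. The relations $v(stab)=v(sa)+v(tb)$ give
\begin{equation}\label{lambda}
\lambda(s)=v(sb)-v(b),\qquad\lambda(st)=\lambda(s)+\lambda(t)\quad\text{if }s,t,st\in T^*.
\end{equation}
If $s\notin k$, then $\lambda(s)=v(s)\sim s'$. If $s\in k^\times$, then $\lambda(s)$ is defined over $\acl(a')$ and over $\acl(b')$, so $\lambda(s)=0$.

For $(x,y,r)\in\mathscr T$, the elements $x/r$ and $y/r$ are algebraically dependent. Hence
\[
v(x)-v(r)=v(x/r)\sim v(y/r)=v(y)-v(r),
\]
and Lemma \ref{two-groups} applies to this triple. As $\Ga$ and $\Gm$ are not isogenous, either (a) holds for all triples in $\mathscr T$ or (b) holds for all of them.

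\emph{Step 3: Case} (a) \emph{leads to} (L).
We identify $V_G$ with $V_H$ by a quasi-isogeny. Then $u(x)$ and $v(x)$ span the same line for each $x\in T_1$. In view of \eqref{lambda}, it remains to treat a relation $r=s+t$ with $s,t\in T^*$ and $r\in T\setminus k$. We have
\[
u(ra)+u(b)=u(ra+b)=u(sa)+u(ta+b)=u(sa)+u(ta)+u(b).
\]
So $v(ra)$ lies in the span of $v(sa)$ and $v(ta)$. It follows that
\[
\lambda(r)=d_1\lambda(s)+d_2\lambda(t)+d_3v(a)
\]
with $d_i\in D_H$. The field $\acl(\lambda(s),\lambda(t))$ contains $r'$ and does not contain $a'$. Hence $d_3=0$, which proves (L).

\emph{Step 4: Case} (b) \emph{leads to} (F).
For each triple in $\mathscr T$, Lemma \ref{two-groups} gives $\varphi$, $\rho$ and three elements of $\Omega^\times$. Suppose that two triples share an entry $x$. By Remark \ref{uniqueness}, we may twist the data of the second triple so that both triples assign the same element to $x$. Then they have the same $\varphi$ and the same $\rho$, because $u(x)$ and $v(x)$ are non-zero. We do this first for the triples which contain $c$, and then for the others. In this way all triples get the same $\varphi$ and $\rho$.

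An element of $\Omega\setminus K$ is determined by its classes in $V_{\Ga}$ and $V_{\Gm}$. So for each entry $x$ of a triple in $\mathscr T$, we have a well defined element $\tau(x)\in\Omega^\times$ which represents $\varphi u(x)$ and $\rho v(x)$. The map $\tau$ is additive on every triple in $\mathscr T$. For a multiplicative triple of such entries, we have
\[
\tau(xy)=\kappa(x,y)\,\tau(x)\tau(y)\qquad\text{with }\kappa(x,y)\in K^\times.
\]
Let $(x,y,xy)$ be a multiplicative triple in $T_1$. From $\tau(x(y+c))=\tau(xy)+\tau(xc)$, we get
\[
\kappa(x,y+c)\,(\tau(y)+\tau(c))=\kappa(x,y)\,\tau(y)+\kappa(x,c)\,\tau(c).
\]
The elements $\tau(y)$ and $\tau(c)$ are algebraically independent, so $\kappa(x,y)=\kappa(x,c)$. By symmetry, we also have $\kappa(x,y)=\kappa(y,c)$. Hence $\kappa(sa,tb)$ depends neither on $t$ nor on $s$. Denoting its value by $\kappa$, we have
\begin{equation}\label{tau-product}
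\tau(stab)=\kappa\,\tau(sa)\,\tau(tb)\qquad(s,t\in T^*).
\end{equation}

Put $\theta(s)\coloneqq\tau(sa)/\tau(a)$ for $s\in T^*$, and put $\theta(0)\coloneqq0$. For $s\in T^*$, the class of $\theta(s)$ in $V_{\Gm}$ is $\rho\lambda(s)$. So $\theta(s)\in K$ for $s\in k$, and $\theta(s)\sim s'$ otherwise.

Comparing \eqref{tau-product} for $(t,1)$ and $(1,t)$ gives $\tau(tb)=\theta(t)\tau(b)$. If $st\in T^*$, then comparing it for $(s,t)$ and $(st,1)$ gives $\theta(st)=\theta(s)\theta(t)$. Finally, we have $\tau(ra+b)=\theta(r)\tau(a)+\tau(b)$ for all $r\in T$. If $r=s+t$ with $s,t\in T^*$, then additivity on the triple $(sa,ta+b,ra+b)$ gives $\theta(r)=\theta(s)+\theta(t)$. This proves (F).
\end{proof}

\section{Homotopy types which determine the characteristic}\label{sec-proofs}

\begin{proof}[Proof of Theorem \ref{thm-rigidity}]
\emph{Step 1: The configuration.}
As $|j|>1$, we may enlarge $R$ so that $j$ and $j-1728$ are units in $R$. The equation
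\begin{equation}\label{weierstrass}
y^2+xy=x^3+a_4x+a_6,\qquad a_4=\frac{-36}{j-1728},\quad a_6=\frac{-1}{j-1728},
\end{equation}
has discriminant $j^2/(j-1728)^3$. It defines an elliptic curve $E$ over $R$ with invariant $j$. For $x\neq0$, it is equivalent to
\begin{equation}\label{separated}
(y/x)^2+(y/x)=(x^3+a_4x+a_6)/x^2.
\end{equation}
Let $\Omega_0$ be an algebraic closure of the rational function field $k(w_1,w_2,w_3)$. Choose $P_1,P_2\in E(\Omega_0)$ such that $(P_1,P_2)$ is generic in $E\times E$ over $k$. Put $P_3\coloneqq P_1+P_2$ and write $P_i=(x_i,y_i)$.

Next, choose a finite non-collinear set $\mathscr H\subset\Pbb^2(k)$ such that every line through two of its points contains a third one. In characteristic zero, we take the nine flexes of a smooth cubic. In characteristic $p$, we take $\Pbb^2(\F_p)$. By the Sylvester--Gallai theorem, there is no such set in $\Pbb^2(\Q)$. We represent the points of $\mathscr H$ by linear forms in $w_1,w_2,w_3$.

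The following computations need only finitely many additions, multiplications and divisions:
\begin{itemize}
\item checking a finite set of defining relations for the ring $R$ in a finite set of generators, which includes $j$, $a_4$ and $a_6$;
\item evaluating both sides of \eqref{weierstrass} and \eqref{separated} at $P_1$, $P_2$ and $P_3$;
\item computing $x_3,y_3$ from $x_1,y_1,x_2,y_2$ by the chord formulas;
\item computing the linear forms in $\mathscr H$ from $w_1,w_2,w_3$.
\end{itemize}
Let $T\subset\Omega_0$ consist of $0$, $1$, $-1$, and all inputs and intermediate and final results of these computations. Let $S$ be given by Proposition \ref{dichotomy}.

\emph{Step 2: The threefold $Y$.}
There is a smooth projective curve over $k$ whose Berkovich space has first Betti number three, for instance a smooth plane quartic whose reduction is a union of four general lines. Let $C$ be a smooth projective curve with finite morphisms to this curve and to $E_k$. By \ref{comparison}, we have $\dim H^1(C^\an,\Q)\geq2$. Denote the morphism to $E_k$ by $\varepsilon$.

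For each $s\in S$, choose a point $c_s$ of $C$, with values in an algebraic closure of $\Omega_0(S)$, such that $\varepsilon(c_s)$ has $x$-coordinate $s$. For $s=x_i$, we require that $\varepsilon(c_s)=P_i$. Let $W\subset C^S$ be the closure over $k$ of the point $(c_s)_{s\in S}$. Then $\dim W\geq3$, and $W$ surjects onto $C^I$ if and only if $I\subset S$ is algebraically independent.

If $\dim W>3$ and $|I|\leq3$, then all non-empty fibers of $W\to C^I$ have positive dimension. So a hyperplane section of $W$ has the same image in $C^I$. Cutting by general hyperplanes, we obtain an irreducible threefold $Y\subset W$ which has the same image as $W$ in $C^I$ for all $I$ with $|I|\leq3$.

\emph{Step 3: A realization of $S$ on $Z$.}
Let $X$ and $Z$ be as in the theorem, and let $g\colon Z^\an\to X^\an$ be a continuous map which is injective on rational cohomology. The projections give surjective morphisms $f_s\colon X\to C$ with
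\[
\varepsilon f_{x_1}+\varepsilon f_{x_2}=\varepsilon f_{x_3}.
\]
Let $\xi$ be a generator of $H^1(E_k^\an,\Q)$ and put $\xi_s\coloneqq(\varepsilon f_s)^*\xi$. Then $\xi_s$ belongs to $f_s$. We have $\xi_{x_1}+\xi_{x_2}=\xi_{x_3}$, since this relation holds after applying $\gamma$.

The space $C^\an$ is homotopy equivalent to a finite graph, and $f_s\circ g$ is injective on $H^1$. Proposition \ref{fibration} gives a morphism $h_s\colon Z\to C_s$ onto a smooth projective curve over $K$ to which $\eta_s\coloneqq g^*\xi_s$ belongs. We apply Proposition \ref{independence} to $X$, over the completion of $k$, and to $Z$. For $I\subset S$ with $|I|\leq3$, it shows that the following conditions are equivalent:
\begin{itemize}
\item $I$ is algebraically independent over $k$;
\item the cup product of the classes $\xi_s$, $s\in I$, is non-zero;
\item the cup product of the classes $\eta_s$, $s\in I$, is non-zero;
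\item the morphism $(h_s)_{s\in I}\colon Z\to\prod_{s\in I}C_s$ is surjective.
\end{itemize}
Let $\Omega$ be an algebraic closure of $K(Z)$, and let $s'\in\Omega$ be the pullback under $h_s$ of a non-constant rational function on $C_s$. Then $s\mapsto s'$ is a realization of $S$ in $\Omega/K$.

We also have $\eta_{x_1}+\eta_{x_2}=\eta_{x_3}$. We apply Proposition \ref{tate} and evaluate \eqref{sum} at the generic point of $Z$. This gives a Tate curve $E'$ over $K$, a surjective morphism $Z\to E'$, and points $Q_i\in E'(\Omega)$ with
\begin{equation}\label{Q}
Q_i\sim x_i',\qquad Q_1+Q_2=Q_3.
\end{equation}

\emph{Step 4: The realization is not of type} (L).
Suppose that it is. By \eqref{separated}, the non-zero vector $\lambda((y_i/x_i)^2+y_i/x_i)$ is a multiple of $\lambda(y_i/x_i)$ and also of $\lambda(x_i)$. Hence $\lambda(y_i/x_i)$ and $\lambda(y_i)$ are multiples of $\lambda(x_i)$. The chord formulas now give
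\[
\lambda(x_3)=d_1\lambda(x_1)+d_2\lambda(x_2)
\]
with $d_1,d_2\in D_H$. Both coefficients are non-zero, because $x_1',x_2',x_3'$ are pairwise independent. By \eqref{Q} and Lemma \ref{quasi-isogeny}, the group $H$ is isogenous to the Tate curve $E'$. Therefore $D_H=\Q$.

So $\lambda$ maps the linear forms in $\mathscr H$ into the $\Q$-vector space with basis $\lambda(w_1),\lambda(w_2),\lambda(w_3)$. These three vectors are algebraically independent over $K$. Hence vectors in their span are linearly independent if and only if they are algebraically independent. It follows that $\lambda$ embeds $\mathscr H$ into $\Pbb^2(\Q)$, preserving collinearity and non-collinearity. This contradicts the Sylvester--Gallai theorem.

\emph{Step 5: Conclusion.}
By Proposition \ref{dichotomy}, the realization is of type (F). The map $\theta$ sends the generators of $R$ to $K$ and preserves their defining relations. So it induces a ring homomorphism $\theta\colon R\to K$. Let $E^\theta\coloneqq E\otimes_{R,\theta}K$. This is an elliptic curve with invariant $\theta(j)$.

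By the choice of $T$, the points $P_i^\theta\coloneqq(\theta(x_i),\theta(y_i))$ lie in $E^\theta(\Omega)$ and satisfy
\[
P_i^\theta\sim x_i',\qquad P_1^\theta+P_2^\theta=P_3^\theta.
\]
By \eqref{Q} and Lemma \ref{quasi-isogeny}, the curves $E^\theta$ and $E'$ are isogenous. Hence $E^\theta$ is a Tate curve, which means that $|\theta(j)|>1$. Composing $Z\to E'$ with an isogeny $E'\to E^\theta$ proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-characteristic}]
We take $R=\Z[1/p]$ and $j=1/p$ in the $p$-adic case, and $R=\F_p[1/t]$ and $j=1/t$ in the other case. Let $Y$ be given by Theorem \ref{thm-rigidity}. We show that every smooth projective variety $X$ which surjects onto $Y$ has the required property.

Suppose that $Z^\an$ dominates $X^\an$. Replacing $K$ by its finite extension $H^0(Z,\Ocal_Z)$ does not change the topological space $Z^\an$, so we may assume that $Z$ is geometrically integral. By \ref{transfer}, we may then replace $K$ by $\C_K$. Theorem \ref{thm-rigidity} gives a ring homomorphism $\theta\colon R\to K$ with $|\theta(j)|>1$. In the $p$-adic case, this means that $0<|p|<1$ in $K$. So $K$ has characteristic zero and residue characteristic $p$. In the other case, $K$ contains $\F_p$.

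By de Jong's theorem \cite[Thm.~4.1]{dJ}, the threefold $Y$ has a smooth projective alteration. This proves the first claim. If $X_0$ is a projective variety of dimension at least three, then $k(Y)$ embeds over $k$ into a finite extension of $k(X_0)$. Hence some projective alteration of $X_0$ has a surjective morphism to $Y$. By de Jong's theorem again, we may take it to be smooth.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-skeleton}]
The threefold $Y$ in the previous proof is defined over a finite extension of $K_0$. By \cite[Thm.~6.5]{dJ}, after a further finite extension it has a geometrically integral alteration $X$ with a projective strictly semistable model. We may carry out this construction over a finite extension of $\Q_p$ or $\F_p((t))$ and then pass to the completed maximal unramified extension. So the previous proof applies to $X$. The residue field is now algebraically closed, and hence the skeleton $\Delta$ of the model is a deformation retract of $X^\an_{\C_{K_0}}$ \cite[Thm.~5.2]{Ber99}.

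Suppose that $\Delta$ is homotopy equivalent to the skeleton of an SNC-model of $Z$. This skeleton is a retract of $Z^\an$, so $Z^\an$ dominates $X^\an_{\C_{K_0}}$. The claim follows from the previous proof.
\end{proof}

\begin{rem}
There is no analogue of Corollary \ref{cor-skeleton} for projective semistable degenerations over a complex algebraic curve. Such a degeneration spreads out over a finitely generated ring, so its dual complex also occurs in characteristic $p$ for all large primes $p$.
\end{rem}

Theorem \ref{thm-characteristic} fails for curves, as every finite connected graph is homotopy equivalent to the Berkovich space of a curve over any non-archimedean field. Our proof uses cup products in degree three, and so it leaves the following case open.

\begin{question}
Does Theorem \ref{thm-characteristic} hold with a surface in place of the threefold $X$? Can the fundamental group of $X^\an$ alone determine the characteristic and the residue characteristic?
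\end{question}

\end{document}
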